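# Quadratic relations between Bessel moments: their explicit form, and their completeness for odd $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fresán, Sabbah and Yu proved quadratic relations between the moments of products of $k$ Bessel functions. We determine the coefficients for every $k$, proving the Broadhurst–Roberts conjecture in its original form. For every odd $k$ we prove that these relations generate all motivic relations: the motivic Galois group is the full group of orthogonal similitudes.

## 1. Known results and new results

Fix $k\ge3$ and put $m=\lfloor (k-1)/2\rfloor$. With $B_n$ the Bernoulli numbers, define $m\times m$ matrices
$$\mathsf P_{ij}=(-1)^{k-i}2^{k+1-2j}(\pi \mathrm i)^i\int_0^\infty I_0(t)^iK_0(t)^{k-i}t^{2j-1}dt,$$
$$\mathsf B_{ij}=(-1)^{k-i}\frac{(k-i)!\,(k-j)!}{k!}\,\frac{B_{k+1-i-j}}{(k+1-i-j)!}.$$
Fresán, Sabbah and Yu [FSY1] proved that, for $4\nmid k$,
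$$\mathsf P\,\mathsf S^{-1}\,{}^t\mathsf P=(-2\pi \mathrm i)^{k+1}\mathsf B,\tag{1}$$
where $\mathsf S$ is a rational intersection matrix defined by residues. Here $\mathsf P$ is a period matrix of the pure motive $M_k$ of weight $k+1$ constructed in [FSY2], and (1) expresses its self-duality $M_k\otimes M_k\to\mathbb Q(-k-1)$. For $4\mid k$ they proved a variant of size $m-1$. Zhou [Zh] gave an analytic proof for all $k$, with a matrix derived from Vanhove's operators in place of $\mathsf S^{-1}$. Chuang [Ch] treated even powers of $t$.

These works leave two questions open.

* Broadhurst and Roberts [BR] conjectured the relations with a specific, recursively defined matrix. Neither [FSY1] nor [Zh] identifies its matrix with theirs in general. The authors of [FSY1] check this for $k\le22$, and ask whether $k!\,\mathsf S^{-1}$ is always integral.
* For odd $k$, self-duality places the motivic Galois group of $M_k$ inside $\mathrm{GO}_m$. Broadhurst and Roberts conjecture equality [FSY1, §1]. Modular forms describe the cases $k\le 8$ [FSY2, Table 1], but I know of no earlier result for infinitely many $k$.

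We answer both. Put $\vartheta=X\,d/dX$ and
$$L_0=1,\qquad L_1=\vartheta,\qquad L_{a+1}=\vartheta L_a-a(k-a+1)XL_{a-1},\qquad L=L_{k+1}.$$
This is the standard recursion for the symmetric power of the Bessel operator (see [BS]). Define
$$\mathsf D_{ab}=[X^a]\,L(X^{-b})\in\mathbb Z\qquad(1\le a,b\le m).$$

**Theorem A.** *Let $k\geq3$.*

1. *The Broadhurst–Roberts de Rham matrix has entries $(-4)^{-a-b}\mathsf D_{ab}$.*
2. *We have $(-1)^kk!\,\mathsf S^{-1}=\mathsf D$, with row and column $k/4$ of $\mathsf D$ deleted if $4\mid k$. In particular $k!\,\mathsf S^{-1}$ is integral.*
3. *We have $\mathsf P\,\mathsf D\,{}^t\mathsf P=-k!\,(2\pi \mathrm i)^{k+1}\mathsf B$. Hence the Broadhurst–Roberts relations hold as originally stated, for every $k$.*

The main result is the following.

**Theorem B.** *Let $k=2m+1$. The image of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ on the $2$-adic realization $V_k$ of $M_k$ is Zariski dense in $\mathrm{GO}(V_k)$. Hence the motivic Galois group of $M_k$ is $\mathrm{GO}_m$.*

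Motives are Nori motives over $\mathbb Q$. Motivic periods are functions on the torsor of tensor isomorphisms between the de Rham and Betti realizations.

**Corollary C.** *For odd $k$, the relations of Theorem A(3) generate the ideal of all relations between the motivic periods $\mathsf P_{ij}$ over $\mathbb Q[(2\pi \mathrm i)^{\pm(k+1)}]$. Moreover, the motivic Galois group of $M_3\oplus M_5\oplus\dots\oplus M_{2n+1}$ has dimension $1+\binom{n+1}3$, the largest that these relations allow.*

These statements are unconditional. To pass from motivic periods to the numbers themselves requires Grothendieck's period conjecture. The symplectic analogue of Theorem B for even $k$ is not proved here.

To prove Theorem B we compute the filtered Frobenius module of $M_k$ at $2$. Its Frobenius eigenvalues are known: Haessig [Ha] identified them with those of $U_2$ on $S_{k+2}(\Gamma_1(4))$, whose slopes were found by Buzzard and Kilford [BK]. The new point is the position of the Hodge filtration relative to the eigenvectors. Consecutive eigenvectors are linked by a $2$-adic analytic function of $k$. We show that this function has exactly one zero, and self-duality tells us where it is.

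## 2. Proof of Theorem A

For a $\mathbb Q[X]$-algebra $A$ of series stable under $\vartheta$, let $\mathcal E_A=Av_0\oplus Av_1$ be the Kloosterman connection. Its covariant derivative along $\vartheta$ is given by $\nabla v_0=v_1$ and $\nabla v_1=Xv_0$. Let $\mathcal S_A=\mathrm{Sym}^k\mathcal E_A$, with basis $u_a=v_0^{k-a}v_1^a$. Put
$$I=\sum_{n\ge0}\frac{X^n}{n!^2},\qquad \partial=I^2\vartheta,\qquad \mathbf a=v_0/I,\qquad \mathbf b=Iv_1-(\vartheta I)v_0 .$$
Writing $\partial$ also for $I^2\nabla$, we have $\partial\mathbf a=\mathbf b$ and $\partial\mathbf b=0$. The next lemma is a form of Bol's identity.

**Lemma 1.** *A section $e\in\mathcal S_A$ satisfies $\nabla e\in Au_0$ if and only if*
$$e=e(\psi):=\sum_{a=0}^k(-1)^{k-a}\frac{k!}{a!}(L_a\psi)\,u_{k-a}$$
*for some $\psi\in A$, and then $\nabla e=(L\psi)u_0$. Moreover $L=I^{-k-2}\partial^{k+1}I^{-k}$.*

*Proof.* For $e=\sum e_au_a$, the coefficient of $u_a$ in $\nabla e$ is
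$$\vartheta e_a+(k-a+1)e_{a-1}+(a+1)Xe_{a+1}.$$
Solving downwards from $e_k=(-1)^kk!\,\psi$ gives the first claim.

Now write $e(\psi)=\sum\epsilon_l\mathbf a^{k-l}\mathbf b^l$. Then $\epsilon_k=(-1)^kk!\,I^{-k}\psi$. The equation $\partial e=I^{k+2}(L\psi)\mathbf a^k$ says that $\partial\epsilon_l=-(k-l+1)\epsilon_{l-1}$ for $l\ge1$ and $\partial\epsilon_0=I^{k+2}L\psi$. The formula for $L$ follows. ∎

**Part (1).** We recall the definition from [BR, §5], also reproduced in [AB]. Put $u=t^2/4$ and
$$C(t)=\frac{32(1-J_0^2-tJ_0J_1)}{3t^4},\qquad \frac{J_0^2}{C}=\sum_n\mathsf v_n\frac{u^n}{n!},\qquad \frac{2J_0J_1}{tC}=\sum_n\mathsf w_n\frac{u^n}{n!}.$$
Define $H_s(y,z)$ by $H_{-1}=0$, $H_0=1$ and
$$H_s=zH_{s-1}-(s-1)yH_{s-2}-\sum_{n=1}^{s-1}\binom{s-1}n(\mathsf v_nH_{s-n}-\mathsf w_nzH_{s-n-1}).$$
Put $d_s(c)=H_s(3c/2,\,k+2-2c)/(4^ss!)$. The Broadhurst–Roberts matrix is
$$D^{\rm BR}_{ab}=\sum_{c=-b}^ad_{a-c}(-c)\,d_{b+c}(c)\,c^{k+1}.$$

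Set $X=-u$, so that $I=J_0(t)$ and $\vartheta I=-tJ_1(t)/2$. Let $Q=X+O(X^2)$ solve $\partial Q=Q$, and let $\mathcal H=I^{-k-2}(X/Q)^c$. Then
$$\vartheta\log\mathcal H=-(k+2)\vartheta I/I+c(1-I^{-2}).$$
With $y=3c/2$ and $z=k+2-2c$, this reads
$$\frac{J_0^2}{C}\,\frac{d\mathcal H}{du}=\Big(z\,\frac{2J_0J_1}{tC}-yu\Big)\mathcal H .$$
Comparing coefficients of $u^{s-1}/(s-1)!$ gives exactly the recursion for $H_s$. Thus $\mathcal H=\sum_s d_s(c)(-4X)^s$. Since $dQ/Q=I^{-2}dX/X$,
$$[Q^c]\,(X^{-b}I^{-k})=[X^{b+c}]\,\mathcal H=(-4)^{b+c}d_{b+c}(c).$$
By Lemma 1,
$$\mathsf D_{ab}=\operatorname{res}_0\,X^{-a}I^{-k}\,\partial^{k+1}(X^{-b}I^{-k})\,\frac{dQ}Q=(-4)^{a+b}D^{\rm BR}_{ab}.$$
This proves (1). It also shows that ${}^t\mathsf D=(-1)^{k+1}\mathsf D$.

**Part (2).** We use the following description from [FSY1, §3]. Middle de Rham cohomology consists of the classes $Pu_0\,dX/X$, with $P\in\langle X,\dots,X^m\rangle$, for which $Pu_0=\nabla\hat e$ has a solution over $\mathbb C((1/X))$. The pairing is
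$$\mathsf S(P,P')=\operatorname{res}_\infty\langle\hat e,P'u_0\rangle\,dX/X,\qquad \langle u_a,u_0\rangle=(-1)^k\delta_{ak}.$$
If $4\nmid k$, the basis is $P_j=X^j$. If $4\mid k$, it is $P_j=X^j-\gamma_jX^{k/4}$ for $j\ne k/4$, with certain constants $\gamma_j$.

The operator $L$ has degree at most $m+1$ in $X$. So for $1\le b\le m$,
$$L(X^{-b})=P^++P^-,\qquad P^+=\sum_{a=1}^m\mathsf D_{ab}X^a,\qquad P^-\in\mathbb Z[X^{-1}].$$
At infinity $u_0=\sum_cy_c\epsilon_c$, where $c=-k,-k+2,\dots,k$ and $y_c\in e^{2c\sqrt X}X^{-k/4}\mathbb C[[X^{-1/2}]]$. The $\epsilon_c$ are horizontal, and $\langle\epsilon_c,\epsilon_{c'}\rangle=0$ unless $c+c'=0$.

Termwise integration, as in [FSY1, §3], gives a primitive $\hat n=\sum\xi_c\epsilon_c$ of $P^-u_0$ over $\mathbb C((1/X))$. Here $\xi_c=e^{2c\sqrt X}O(X^{-k/4-1/2})$ for $c\ne0$, and $\xi_0=O(X^{-k/4})$. The index $c=0$ occurs only for even $k$. For both parities we get $\langle\hat n,u_0\rangle=O(X^{-m-1})$, so $\hat n$ contributes no residue against $P_j$.

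Now $e(X^{-b})-\hat n$ is a primitive of $P^+u_0$, and $\langle e(X^{-b}),u_0\rangle=k!\,X^{-b}$. Hence $P^+$ lies in the span of the $P_j$, and
$$\mathsf S(P^+,P_j)=-k!\,\delta_{bj}\qquad(b,j\neq k/4).$$
Let $\mathsf D'$ be $\mathsf D$, with row and column $k/4$ deleted if $4\mid k$. We have shown that ${}^t\mathsf D'\,\mathsf S=-k!$. By the symmetry of $\mathsf D$, this is (2).

**Part (3).** Let $\Gamma$ be the matrix whose columns are the coefficient vectors of the $P_j$. The columns of $\mathsf D$ lie in their span, and by symmetry so do its rows. Hence $\mathsf D=\Gamma\,\mathsf D'\,{}^t\Gamma$.

The middle quadratic relation of [FSY1, §5] is bilinear in the homology classes. It therefore holds for all the cycles $\alpha_1,\dots,\alpha_m$ of that paper, even when they are dependent in middle homology. Their period matrix is $\mathsf P\Gamma$ and their intersection matrix is $\mathsf B$ [FSY1, §§4–5]. So
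$$(\mathsf P\Gamma)\,\mathsf S^{-1}\,{}^t(\mathsf P\Gamma)=(-2\pi\mathrm i)^{k+1}\mathsf B,$$
and (2) gives the stated identity.

After reversing the order of the cycles, the period and Betti matrices of [BR] have entries $\mathrm i^i(-4)^j(-2\sqrt\pi)^{-k-1}\mathsf P_{ij}$ and $\mathrm i^{k+i+j-1}2^{-k-1}k!\,\mathsf B_{ij}$. By (1), our identity is therefore their conjecture. ∎

## 3. Bessel and Legendre equations over $\mathbb Q_2$

From now on $k=2m+1$. Let $v$ be the $2$-adic valuation, with $|2|=1/2$.

With the Jacobi theta constants of nome $q$, put
$$T=\frac{\theta_2^4}{4\theta_3^4}=4q-32q^2+\cdots,\qquad J=T(1-4T),\qquad F=\theta_3^2.$$
Classically $F={}_2F_1(\tfrac14,\tfrac14;1;16J)$ and $q\,dT/dq=JF^2$. Let $\sigma$ be the substitution $q\mapsto q^2$, and let $s=\sigma(\theta_2^2/\theta_3^2)$, an odd series in $q$. Landen's transformation reads
$$T=\frac s{(1+s)^2},\qquad \sigma T=\frac{s^2}4,\qquad F=(1+s)\,\sigma F.\tag2$$
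In particular $s\in T+T^2\mathbb Z[[T]]$. Put $y=2T$.

**Lemma 2.** *There are $c\in1+4\mathbb Z_2$ and $\varepsilon,h\in1+y\mathbb Z_2[[y]]$ with*
$$\varepsilon\equiv1+2y,\qquad h\equiv\sqrt{1-4y}=1-2y-2y^2-\cdots\pmod 4,$$
*such that the substitution $X=cT\varepsilon$ gives $I(X)=hF$ and $\partial=q\,d/dq$.*

*Proof.* Put $\zeta=-3J$, and let a prime denote $\zeta\,d/d\zeta$. The ring $\mathcal R=\mathbb Z_2[[y]]$ equals $\mathbb Z_2[[2\zeta]]$. Let
$$u=(1-16J)^{1/4}F=\sqrt{1-4y}\,F.$$
The hypergeometric equation $(1-16J)F''-8JF'-JF=0$ and the formula for $dT/dq$ become
$$u''=\zeta(1+16\zeta/3)^{-2}u,\qquad q\frac d{dq}=u^2\zeta\frac d{d\zeta}.$$

We look for $X=\zeta e^\delta$, and put $\rho=1+\delta'$. Since $\vartheta^2I=XI$, the series $\rho^{-1/2}I(X)$ satisfies the same equation as $u$ provided that
$$e^\delta\rho^2-\frac{\delta'''}{2\zeta\rho}+\frac{3(\delta'')^2}{4\zeta\rho^2}=(1+16\zeta/3)^{-2}.\tag3$$
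The right side lies in $1+16\mathcal R$. Write the left side as $1+\mathcal M\delta+\mathcal N(\delta)$, where $\mathcal M\delta=\delta+2\delta'-\delta'''/(2\zeta)$. We have
$$\mathcal M(2\zeta)^n=(2n+1)(2\zeta)^n-n^3(2\zeta)^{n-1}.$$
So $(\mathcal M-1)^2\equiv0\pmod 2$, and $\mathcal M$ is an isometric automorphism of $\mathcal R$ for the $2$-adic norm. The nonlinear part $\mathcal N$ vanishes at $0$ and has Lipschitz constant at most $1/8$ on $16\mathcal R$. By contraction, (3) has a solution $\delta\in16\mathcal R$.

A power series solution of the equation for $u$ is determined by its constant term. Hence $I(X)=\rho^{1/2}u$, and $I^2\vartheta=u^2\zeta\,d/d\zeta=q\,d/dq$. Take
$$c=-3e^{\delta(0)},\qquad \varepsilon=(1-2y)e^{\delta-\delta(0)},\qquad h=\rho^{1/2}\sqrt{1-4y}.\qquad∎$$

We use this substitution from now on. Put $\|\sum a_nT^n\|_r=\sup|a_n|r^n$. Let $\mathcal A$ be the ring of series over $\mathbb Q_2$ for which this is finite for some $r>1/4$. Replacing $T$ by $X$ changes neither $\mathcal A$ nor the norms with $r\le1$.

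## 4. Eigenfunctionals of $U$

Let $U(\sum a_nq^n)=\sum a_{2n}q^n$, and $U_w=F^{-w}UF^w$ for $w\in\mathbb Z$. By (2), $T^jF^w=s^j(1+s)^{w-2j}\sigma(F)^w$. Taking the even part in $s$ gives
$$U_w(T^j)=\sum_{i\ge j/2}4^iG_{ij}T^i,\qquad G_{ij}=\binom{w-2j}{2i-j}.\tag4$$
In particular $U_w$ does not increase $\|\cdot\|_r$ for $1/4\le r\le1$.

In this section $w=2\mu+3$, where $\mu$ is a variable. We work over the Tate algebra $\mathcal O=\mathbb Z_2\langle\mu\rangle$. Matrices are indexed by $i,j\ge1$, and $\Delta=\mathrm{diag}(4^i)$. The following type of factorization goes back to Buzzard and Calegari [BC].

**Lemma 3.** *In the basis $y^j$, the matrix of $U_w$ is $A^-\Delta A^+$, where $A^-$ is lower unitriangular, $A^+$ is upper triangular, and $A^\pm\equiv1\pmod{2\mathcal O}$. More precisely,*
$$A^-_{j+d,j}\in2^d\binom{\mu+1-j}d(1+2\mathcal O),\qquad A^+_{j,j+d}\in2^d\mathcal O.$$

*Proof.* Put $t_n=n(w-n)$, so that $t_a-t_b=(a-b)(w-a-b)$. Then
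$$(w-2j)(w-2j-1)G_{i,j+1}=(t_{2i}-t_j)G_{ij}.$$
Hence $G_{ij}=G_{i1}Q_j(t_{2i})/p_j$, where
$$Q_j(t)=\prod_{0<a<j}(t-t_a),\qquad p_j=\prod_{0<a<j}(w-2a)(w-2a-1).$$
Expand $Q_j=\sum_{l\le j}r_{lj}N_l$ in the Newton basis $N_l=\prod_{0<a<l}(t-t_{2a})$. Here $r_{lj}\in\mathbb Z[w]$ and $r_{jj}=1$. This gives a triangular factorization $G=G^-G^+$ with
$$G^-_{il}=\frac{G_{i1}N_l(t_{2i})}{G_{l1}N_l(t_{2l})}=\binom{\mu+1-l}{i-l}\prod_{a=l}^{i-1}\frac{w-2a-2}{2a+1}\prod_{a=1}^{l-1}\frac{w-2i-2a}{w-2l-2a},$$
$$G^+_{ll}=\frac{G_{l1}N_l(t_{2l})}{p_l}=\prod_{a=0}^{l-1}\frac{w-2l-2a}{2a+1},\qquad G^+_{lj}=\frac{G^+_{ll}\,r_{lj}}{\prod_{a=l}^{j-1}(w-2a)(w-2a-1)}.$$

The matrix $G^+=(G^-)^{-1}G$ has no pole at an odd integer $w$, and $G^+_{ll}$ has no zero there. So the monic polynomial $\prod_{a=l}^{j-1}(w-2a-1)$ divides $r_{lj}$ in $\mathbb Z[w]$. Every $w-2a$ lies in $1+2\mathcal O$. Therefore $G^+_{lj}\in\mathcal O$ and $G^+_{ll}\in1+2\mathcal O$.

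Take $A^-_{il}=2^{i-l}G^-_{il}$ and $A^+_{lj}=2^{j-l}G^+_{lj}$. The congruence for $A^-$ holds because $2^d/d!\in2\mathbb Z_2$ for $d\ge1$. ∎

**Proposition 4.** *For $i\ge1$ there are $\alpha_i\in4^i\mathcal O^\times$ and linear forms $\lambda_i$ on $y\mathcal O[[y]]$ with $\lambda_iU_w=\alpha_i\lambda_i$ and the following properties.*

1. *The matrix $C_{ij}=\lambda_i\big((2X/c)^jh^w\big)$ factors as $C^-C^+$, with $C^-$ lower unitriangular and $C^+$ upper triangular, both $\equiv1\pmod 2$.*
2. *We have $C^-_{j+1,j}\in2\mu+4\mathcal O$. At every integer value of $\mu$ we have $C^-_{j+2,j}\equiv2\pmod4$.*
3. *At every integer value of $\mu$, the form $\lambda_i$ extends continuously to $T\mathcal A$.*

*Proof.* Put $K=A^+A^-$, so $K\equiv1\pmod 2$. Consider row vectors $\xi$ with $\xi_i=1$, with $\xi_j\in2\mathcal O$ for $j<i$, and with $\xi_j\in4^{j-i}\mathcal O$ for $j>i$. On this complete set, the map
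$$\xi_j\longmapsto\begin{cases}4^{j-i}(\xi K)_j/(\xi K)_i&(j>i),\\ \xi_j-(\xi K)_j+4^{i-j}(\xi K)_i\,\xi_j&(j<i)\end{cases}$$
is a contraction for the sup norm. Its fixed point satisfies $\xi K\Delta=\alpha_i\xi$, where $\alpha_i=4^i(\xi K)_i$.

Put $\lambda_i=\xi A^+$. Then $\lambda_iU_w=\xi K\Delta A^+=\alpha_i\lambda_i$, and $\lambda_i(y^j)\in2^{j-i}\mathcal O$ for $j\geq i$. The matrix $\Lambda$ with rows $\lambda_i$ is $\equiv1\pmod 2$. For $j<i$ we have $(\Lambda A^-)_{ij}=(\xi K)_j\in4\mathcal O$.

Let $\Theta$ be the lower unitriangular matrix whose $j$th column lists the coefficients of
$$(2X/c)^jh^w=y^j\varepsilon^jh^w.$$
Since $h^2\equiv1\pmod4$, the binomial series gives $h^w\equiv h\pmod{4\mathcal O[[y]]}$. By Lemma 2, $\Theta\equiv1\pmod2$ and
$$\Theta_{j+1,j}\equiv2j+2,\qquad\Theta_{j+2,j}\equiv2\pmod4.$$
Now $C=\Lambda\Theta\equiv1\pmod2$, which gives (1). Modulo $4$, multiplying matrices that are $\equiv1\pmod2$ adds their off-diagonal entries. Thus
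$$C^-_{ij}\equiv\Theta_{ij}-A^-_{ij}\pmod{4\mathcal O}\qquad(i>j),$$
and (2) follows from Lemma 3.

For (3), the values $\lambda_i(T^j)$ are bounded. Suppose $|\lambda_i(T^j)|=O(r^j)$ for some $r\le1$. Then (4) and $\lambda_i=\alpha_i^{-1}\lambda_iU_w$ give the same bound with $\sqrt r/2$ in place of $r$. Iterating gives the bound for every $r>1/4$. ∎

## 5. The filtered Frobenius module of $M_k$

Now take $\mu=m$, so that $w=k+2$.

### 5.1 Geometry

Put $x_i'=X/x_i$ and $R=\mathbb Q_2[x_1,x_1',\dots,x_k,x_k']$, graded by $\deg x_i=1$ and $\deg X=2$. Let $R_+$ be its part of positive degree, and let $f=\sum_i(x_i+x_i')$.

Let $\mathbb T$ be the $k$-dimensional torus whose characters are the Laurent monomials of degree $0$, and let $\Omega$ be its invariant volume form. Put $Z=\{f=0\}\subset\mathbb T$ and $Y=\mathbb T\smallsetminus Z$. These schemes are defined over $\mathbb Z$. The ring $R$ is the semigroup ring of the cone over the Newton polytope of $f$.

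The polynomial $f$ is nondegenerate in characteristics $0$ and $2$. Indeed, the monomials on a proper face are part of a basis of the lattice of Laurent monomials. A singular point of $Z$ would satisfy $x_i^2=X$ and $\sum x_i=0$, which is impossible for odd $k$. So, over $\mathbb Z_2$, $Y$ is the complement of a relative normal crossings divisor in a smooth projective toric scheme.

By the comparison theorems [Fa, Be, Sh, BaC], $H^k_{\text{ét}}(Y_{\overline{\mathbb Q}},\mathbb Q_2)$ is therefore crystalline at $2$. Its module $D_{\rm cris}$ is $H^k_{\rm dR}(Y/\mathbb Q_2)$, with the Hodge filtration and the Monsky–Washnitzer Frobenius $\varphi$.

The residue makes
$$PH=\operatorname{coker}\big(H^{k-1}(\mathbb T)\to H^{k-1}(Z)\big)(-1)$$
a quotient of $H^k(Y)$. Define
$$D_0=X\partial_X+\sum_ix_i',\qquad D_i=x_i\partial_{x_i}+x_i-x_i'.$$
For $b$ homogeneous of degree $n\ge1$, put
$$\mathcal L(b)=(-1)^n(n-1)!\,b/f^n,\qquad\Phi(b)=[\mathcal L(b)\Omega]\in PH_{\rm dR}.$$
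Batyrev's theorem [Ba, §§7–8] says that $\Phi$ induces an isomorphism $R_+/\sum_{i=0}^kD_iR\cong PH_{\rm dR}$, and maps elements of degree $n$ into $\mathrm{Fil}^{k+1-n}$.

We have $R/\sum_{i\ge1}D_iR=\mathcal E_{\mathbb Q_2[X]}^{\otimes k}$. In the $i$th factor $v_0=1$ and $v_1=x_i$, and $D_0$ induces $\nabla$. Permutations act on $\Omega$ by the sign. So the sign part $H$ of $PH_{\rm dR}$ is
$$H\cong\mathcal S_+/\nabla\mathcal S,$$
where $\mathcal S=\mathcal S_{\mathbb Q_2[X]}$ is graded by $\deg u_a=a$ and $\mathcal S_+$ is its part of positive degree.

The leading part of $\nabla$ is $\mathbb Q_2[X]$-linear of degree $1$. Its eigenvalues $(k-2a)\sqrt X$ are nonzero, so it is injective, and its cokernel has Hilbert series $(1-t^{k+1})/(1-t^2)$. Hence $\dim H=m$. The classes $\omega_j=\Phi(X^ju_0)$, $1\le j\le m$, form a basis, because the $X^ju_0$ remain independent in $H^1_{\rm dR}(\mathbb G_m,\mathrm{Sym}^k\mathrm{Kl}_2)$ [FSY1, §3].

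The variety $Z$ is the quotient by $\pm1$ of the hypersurface $\sum(y_i+y_i^{-1})=0$ used in [FSY2]. So, by definition, $M_k$ is the sign part of $\mathrm{gr}^W_{k-1}H_c^{k-1}(Z)(-1)$. Poincaré duality and the self-duality of $M_k$ identify it with the sign part of $(W_{k-1}H^{k-1}(Z))(-1)$. This injects into $PH$ for weight reasons, and has rank $m$. Therefore $H=D_{\rm cris}(V_k)$.

The Hodge weights of $M_k$ are $2,4,\dots,k-1$, each once [FSY2, Theorem 1.8]. It follows that
$$\mathrm{Fil}^{k+1-2j}H=\langle\omega_1,\dots,\omega_j\rangle.\tag5$$

### 5.2 Frobenius

By (2) and Lemma 2, the series $g=\sigma(I)/I=\sigma(h)/((1+s)h)$ is a unit of $\mathcal A$.

**Proposition 5.** *The map $P\mapsto\Phi(Pu_0)$ extends continuously to $X\mathcal A$. There is $\gamma\in\mathbb Q_2^\times$ such that*
$$\varphi\,\Phi(Pu_0)=\gamma\,\Phi\big(\sigma(P)g^wu_0\big)\qquad(P\in X\mathcal A).$$

*Proof.* The first two steps follow Dwork's construction of the Bessel crystal [Dw].

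*Step 1: Dwork's operator.* Let $R^\dagger$ consist of the series $\sum a_bb$, over monomials $b$ of $R$, such that $|a_b|\rho^{\deg b}$ is bounded for some $\rho>1/2$. Since $|n!|\le(n+1)2^{-n}$, the map $\mathcal L$ extends continuously from $R_+^\dagger$ to the weak completion of $\mathcal O(Y)$. Exact overconvergent forms are a closed subspace, as the cohomology is finite-dimensional. So $\Phi$ also extends continuously.

Let $\sigma_0$ send $x_i\mapsto-x_i^2/2$ and $X\mapsto X^2/4$. It induces the standard Frobenius lift on $\mathbb T$. Dwork's exponential $\exp(-x-x^2/2)$ converges for $v(x)>3/4$. Hence
$$\phi_0(b)=\sigma_0(b)\exp(\sigma_0f-f)$$
preserves $R^\dagger$ and $R^\dagger_+$. It satisfies $D_i\phi_0=2\phi_0D_i$.

We claim that $2\mathcal L\phi_0=\sigma_0\mathcal L$ on $R_+^\dagger$. For $b$ homogeneous of degree $n$ we have $\mathcal L\phi_0(b)=\sigma_0(b/f^n)\,\tau_n$, where $\tau_n=\mathcal L\phi_0(f^n)$. Let $E=2D_0+\sum_{i\geq1}D_i$, which is the degree operator plus multiplication by $f$. Directly from the definition, $\mathcal L(Eb)$ is minus the constant term of $b$. Apply this to $b=\phi_0(f^n)$, using $Ef^n=nf^n+f^{n+1}$. We get $2\tau_1=-1$, and $\tau_{n+1}=-n\tau_n$ for $n\ge1$. Thus $2\tau_n=(-1)^n(n-1)!$, which proves the claim.

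Since $\sigma_0\Omega=2^k\Omega$, we obtain
$$\varphi\Phi=2^{k+1}\Phi\phi_0.\tag6$$

*Step 2: reduction to $\mathcal E$.* In one variable, modulo the image of $D_1$, we have $x'\equiv x$ and $x^{n+1}\equiv Xx^{n-1}-nx^n$ for $n\geq1$. The same recursion holds for $x'$. This is the recursion of the Lommel polynomials. By their explicit formula, the coefficient of $X^lv_a$ in the reduction of $x^n$ is a binomial coefficient times a product of $d=n-2l-a$ consecutive integers, up to sign. It is thus divisible by $d!$.

Since $|d!|\rho^{-d}$ is bounded for $\rho>1/2$, reduction extends continuously to $R^\dagger\to\mathcal E_{\mathcal A}^{\otimes k}$. By density of polynomials, $\Phi$ factors through reduction and kills the image of $\nabla$. Likewise $\phi_0$ descends to the $k$th tensor power of a continuous $\sigma_0$-semilinear map $\phi_0$ of $\mathcal E_{\mathcal A}$, with $\nabla\phi_0=2\phi_0\nabla$.

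*Step 3: change of Frobenius lift.* We have
$$\sigma X/\sigma_0X=c^{-1}(1+s)^4\sigma(\varepsilon)/\varepsilon^2.$$
Its logarithm $\ell$ satisfies $\|\ell\|_r\le1/4$ for $r\le1/2$. Also, $\nabla$ does not increase $\|\cdot\|_r$ for $r\leq1$. Hence the series
$$\phi_1=\sum_{n\ge0}\frac{\ell^n}{n!}\phi_0\nabla^n,\qquad \mathcal K=\sum_{n\ge1}\frac{\ell^n}{n!}\phi_0\nabla^{n-1}$$
converge on $\mathcal E_{\mathcal A}$ and its tensor powers. By the Taylor and Leibniz formulas, $\phi_1$ is $\sigma$-semilinear and compatible with tensor products.

Put $\kappa=2+\vartheta\ell=\vartheta\log\sigma X$. From $\partial\sigma=2\sigma\partial$ we get $\kappa=2g^2$. Termwise differentiation gives
$$\nabla\phi_1=\kappa\phi_1\nabla,\qquad\nabla\mathcal K=\kappa\phi_1-2\phi_0.$$
So (6) becomes
$$\varphi\Phi(e)=2^{k+1}\Phi(g^2\phi_1e).\tag7$$

*Step 4: identification of $\phi_1v_0$.* Over $\mathbb Q_2[[X]]$ we have $\partial\phi_1=2\phi_1\partial$, and the horizontal sections of $\mathcal E$ are the constant multiples of $\mathbf b$. Hence $\phi_1\mathbf a=\gamma_0\mathbf a+\gamma_1\mathbf b$ with constants $\gamma_0,\gamma_1$. That is,
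$$\phi_1v_0=\gamma_0gv_0+\gamma_1g\,\big(I^2v_1-I(\vartheta I)v_0\big).$$
The coefficient $\binom{2n}n/n!^2$ of $X^n$ in $I^2$ has valuation $3-2n$ when $n$ is a power of $2$. So $I^2\notin\mathcal A$, which forces $\gamma_1=0$.

Now (7) gives the proposition with $\gamma=2^{k+1}\gamma_0^k$. This is nonzero because $\varphi$ is bijective. ∎

**Proposition 6.** *The space $H$ has a basis $e_1,\dots,e_m$ of eigenvectors of $\varphi$, with $e_i$ of slope $k+1-2i$, such that*
$$\mathrm{Fil}^{k+1-2j}H=\langle\eta_1,\dots,\eta_j\rangle,\qquad \eta_j=e_j+\sum_{j<i\le m}C^-_{ij}(m)\,e_i.$$

*Proof.* Fix $i\le m$. We first show that $P\mapsto\lambda_i(Ph^w)$ descends to $H$, using the small-slope argument of Coleman [Co].

Let $P\in X\mathbb Q_2[X]$ satisfy $\Phi(Pu_0)=0$. By Lemma 1, $P=L\psi$ for a polynomial $\psi$. Then $Ph^w=\mathcal D(h^{-k}\psi)$, where
$$\mathcal D=h^wLh^k=F^{-w}(q\,d/dq)^{k+1}F^{-k}.$$
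The first expression shows that $\mathcal D$ is bounded for $\|\cdot\|_1$. The second gives $U_w\mathcal D=2^{k+1}\mathcal DU_{-k}$. Therefore
$$\alpha_i^n\lambda_i(Ph^w)=2^{n(k+1)}\lambda_i\big(\mathcal DU_{-k}^n(h^{-k}\psi)\big),$$
and the last factor is bounded in $n$. Since $v(\alpha_i)=2i<k+1$, we get $\lambda_i(Ph^w)=0$.

So there is a linear form $\bar\lambda_i$ on $H$ with $\bar\lambda_i\Phi(Pu_0)=\lambda_i(Ph^w)$. By continuity this holds for all $P\in X\mathcal A$. Moreover
$$U_w(\sigma(P)g^wh^w)=F^{-w}U\sigma(PI^w)=Ph^w.$$
Proposition 5 now gives $\bar\lambda_i\varphi=\gamma\alpha_i^{-1}\bar\lambda_i$.

The matrix $\bar\lambda_i(\omega_j)=(c/2)^jC_{ij}(m)$, with $i,j\le m$, is invertible. Let $(e_i)$ be the basis dual to $(\bar\lambda_i)$. The description of the filtration follows from (5) and Proposition 4(1). The slope of $e_i$ is $v(\gamma)-2i$. The slopes and the Hodge weights have the same sum, so $v(\gamma)=k+1$. ∎

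## 6. Proof of Theorem B

Write $V=V_k$, and let $\mathcal G\subset\mathrm{GO}(V)$ be the Zariski closure of the Galois image.

**Step 1: nonvanishing.** We claim that, for all integers $j,m\ge1$,
$$C^-_{j+1,j}(m)\ne0\ \text{ if }m\ne2j,\qquad C^-_{j+2,j}(m)\ne0.\tag8$$
The second assertion is part of Proposition 4(2).

For the first, apply Proposition 6 to the motive $M_{4j+1}$, which has rank $2j$ and weight $4j+2$. Frobenius multiplies its symmetric pairing by $2^{4j+2}$. Comparing slopes shows that $\langle e_a,e_b\rangle\ne0$ exactly when $a+b=2j+1$. The vector $\eta_j$ lies in $\mathrm{Fil}^{2j+2}$, which is isotropic. So
$$0=\langle\eta_j,\eta_j\rangle=2\,C^-_{j+1,j}(2j)\,\langle e_j,e_{j+1}\rangle,$$
and $C^-_{j+1,j}(2j)=0$.

Now $C^-_{j+1,j}=2\mu+4\beta(\mu)$ with $\beta\in\mathcal O$. Hence
$$C^-_{j+1,j}(m)=2(m-2j)+4\big(\beta(m)-\beta(2j)\big)\in2(m-2j)\,\mathbb Z_2^\times.$$
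This proves (8).

**Step 2: $V$ is irreducible.** Suppose $W$ is a nonzero proper subrepresentation. Since the slopes are distinct, $H_W=D_{\rm cris}(W)$ is spanned by the $e_i$ with $i$ in some subset $\Sigma$.

By Proposition 6, projection to the first $j$ coordinates gives an injection
$$H_W\cap\mathrm{Fil}^{k+1-2j}\longrightarrow\langle e_i:i\in\Sigma,\ i\le j\rangle .$$
Summed over $1\le j\le m$, the dimensions on the left give half the sum of the Hodge weights of $H_W$. Those on the right give half the sum of its slopes. These sums are equal, so every one of these maps is bijective.

For $j\in\Sigma$, the preimage of $e_j$ is $\eta_j$. Thus $\eta_j\in H_W$. By (8), $\Sigma$ is stable inside $\{1,\dots,m\}$ under $j\mapsto j+2$, and under $j\mapsto j+1$ for $j\ne m/2$. So
$$\Sigma=\{a,\dots,m\}\ \text{ with }a>1,\qquad\text{or}\qquad\Sigma=\{m/2\}\cup\{m/2+2,\dots,m\}.$$
The sum $\sum_{i\in\Sigma}(i-\frac{m+1}2)$ is positive in the first case and equals $m^2/8-1$ in the second. It is never zero.

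On the other hand, $\det W$ is a Hodge–Tate character of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$. It is therefore a character of finite order times a power of the cyclotomic character. As $V$ is pure of weight $k+1$, the mean Hodge weight of $W$ is $(k+1)/2$. This says that the sum above is zero, a contradiction.

So $V$ is irreducible, and $\mathcal G$ is reductive.

**Step 3: $\mathcal G^0$ acts irreducibly if $m\ge3$.** The Galois representation $\mathrm{End}_{\mathcal G^0}(V)$ has finite image and is crystalline at $2$. So it is unramified at $2$. Its module $D_{\rm cris}\subset\mathrm{End}(H)$ therefore has slope $0$ and lies in $\mathrm{Fil}^0$.

An element of this module is thus diagonal in the basis $(e_i)$ and preserves the filtration. It preserves each line
$$\langle\eta_j\rangle=\mathrm{Fil}^{k+1-2j}\cap\langle e_j,\dots,e_m\rangle.$$
By (8), its diagonal entries satisfy $d_j=d_{j+2}$, and $d_j=d_{j+1}$ for $j\ne m/2$. For $m\ge3$ it is therefore a scalar. Hence $\mathrm{End}_{\mathcal G^0}(V)=\mathbb Q_2$, and the claim follows by reductivity.

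**Step 4: a reflection.** For an odd prime $p$, the restriction of $V$ to a decomposition group at $p$ is described in [FSY2, §5.1, Theorem 5.8]. It is the sum of an unramified representation and one line for each positive odd $a\le k/p$. On that line, inertia acts through the character of $\mathbb Q_p(\sqrt{\pm2ap})$.

By Bertrand's postulate there is an odd prime $p$ with $k/3<p\le k$. Only $a=1$ occurs for it, so $\mathcal G$ contains the reflection in a vector $\delta$.

We finish with a standard argument (compare [Ka, Chapter 1]). The reflection splits $\mathfrak g=\mathrm{Lie}\,\mathcal G\subset\mathbb Q_2\oplus\wedge^2V$ into eigenspaces $\mathfrak g^+$ and $\mathfrak g^-$. Here $\mathfrak g^-=\delta\wedge N$ for a subspace $N\subset\delta^\perp$.

The algebra $\mathfrak g^+$ preserves $\langle\delta\rangle$. It also preserves $N$, because $[\mathfrak g^+,\mathfrak g^-]\subset\mathfrak g^-$. Moreover $\mathfrak g^-V\subset\langle\delta\rangle\oplus N$. So $\langle\delta\rangle\oplus N$ is stable under $\mathfrak g$.

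If $m\ge3$, Step 3 gives $N=\delta^\perp$. The same holds for $m=2$: otherwise $\mathfrak g$ would consist of scalars, whereas the Hodge weights are distinct. For $m=1$ it is trivial.

Since $\delta\wedge\delta^\perp$ generates $\mathfrak{so}(V)$, the group $\mathcal G$ contains $\mathrm{SO}(V)$. It contains a reflection, so it contains $\mathrm O(V)$. The similitude character is a nonzero power of the cyclotomic character, so $\mathcal G=\mathrm{GO}(V)$.

The Galois action factors through the motivic Galois group, which lies in $\mathrm{GO}_m$. Hence that group equals $\mathrm{GO}_m$. ∎

**Proof of Corollary C.** The matrices $\mathsf S$ and $\mathsf B$ realize the motivic pairing [FSY1]. By Theorem A, the period torsor of $M_k$ is therefore a closed subscheme of
$$\{(P,\tau)\in\mathrm{Mat}_m\times\mathbb G_{\rm m}:\ P\,\mathsf D\,{}^tP=-k!\,\tau\,\mathsf B\},$$
where $\tau$ corresponds to $(2\pi\mathrm i)^{k+1}$. This scheme is a $\mathrm{GO}_m$-torsor. By Theorem B, so is the period torsor. They coincide, which is the first assertion.

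For the second, the similitude characters of the $M_k$ are all powers of the Tate character. So the Lie algebra of the motivic Galois group of the sum, over $\mathbb Q_2$, lies in
$$\mathbb Q_2\oplus\bigoplus_{m=2}^n\mathfrak{so}(V_{2m+1}).$$
It is Galois stable and surjects onto each summand. By Theorem B the summands are irreducible Galois modules, since $\mathfrak{so}_m$ is irreducible under $\mathrm O_m$ for $m\ge2$. They are pairwise non-isomorphic: the $\mathfrak{so}_m$ have distinct dimensions, and $\mathfrak{so}_2$ is a nontrivial character. So the Lie algebra is the whole sum, of dimension $1+\sum_{m\le n}\binom m2=1+\binom{n+1}3$. ∎
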